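\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbf H}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
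\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sing}{\mathrm{sing}}

\title{\Large\bf Gaudin Hamiltonians on unitary representations of $\PGL_N$\\ and the compactness of Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a tensor product of unitary representations of $\PGL_N(F)$, where $F$ is $\R$ or $\C$. One factor is the space of half-densities on the flag variety, a second is induced from the stabilizer of a line, and the others are arbitrary irreducible representations. We show that each space of singular vectors of $M$ has an orthonormal basis of joint eigenvectors for the quadratic and higher Gaudin Hamiltonians. The spectrum is discrete, and for $F=\C$ it consists of opers with real monodromy. We obtain this by proving, over any local field of characteristic zero, that the associated Hecke operators are compact, normal and commuting, with zero common kernel. In particular, the compactness conjecture of Etingof, Frenkel and Kazhdan holds for $\PGL_N$ on the projective line with at least three parabolic points, for every $N$.
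\end{abstract}

\section{Introduction}

Let $\mf g$ be a finite-dimensional simple Lie algebra with Casimir tensor $\Omega$, and let $z_0,\dots,z_\ell$ be distinct numbers. Gaudin \cite{G} discovered the commuting operators
\[
H^i=\sum_{j\ne i}\frac{\Omega^{(ij)}}{z_i-z_j},\qquad i=0,\dots,\ell,
\]
on a tensor product of $\ell+1$ modules over $\mf g$. They belong to a larger commutative algebra, the Gaudin algebra of Feigin, Frenkel and Reshetikhin \cite{FFR}, which preserves the spaces of singular vectors. The basic questions are whether this algebra has a basis of joint eigenvectors and what the eigenvalues are.

For finite-dimensional modules the answers are due to Mukhin, Tarasov and Varchenko \cite{MTV2} and to Rybnikov \cite{Ry}. Cheong and Lam \cite{CL} diagonalized the $H^i$ on tensor products of unitarizable highest weight modules over classical Lie (super)algebras. Cao, Cheong and Lam \cite{CCL} have since treated the whole Gaudin algebra in the general linear case. In all these works the singular weight spaces are finite-dimensional.

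For Lie superalgebras, unitarity leads back to highest weight conditions (see \cite{NS}). For Lie groups, most unitary representations have no highest weight. The singular weight spaces are then infinite-dimensional Hilbert spaces, the Gaudin Hamiltonians are unbounded, and it is not clear that there is any eigenvector. Their diagonalization is the genus zero case of the analytic Langlands correspondence proposed by Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2,EFK4}, following work of Teschner \cite{Te}. It was carried out for $\PGL_2$ in \cite{EFK3}. In this paper, we carry it out for $\PGL_N$.

Let $F$ be a local field of characteristic zero and $G=\PGL_N(F)$. Let $z_0=0$, $z_1=1$, $z_2,\dots,z_\ell$ be distinct points of $F$, where $\ell\ge1$. We consider
\[
M=\pi_0\otimes\pi_1\otimes\cdots\otimes\pi_\ell .
\]
Here $\pi_0$ is the space of square integrable half-densities on the flag variety. The factor $\pi_1$ is unitarily induced from an irreducible unitary representation $\sigma$ of the Levi factor $\GL_{N-1}(F)$ of the stabilizer of a line; for example, it may be any unitary principal series. The factors $\pi_2,\dots,\pi_\ell$ are arbitrary irreducible unitary representations of $G$. Each unitary character $\chi$ of the diagonal torus gives a Hilbert space $M^\sing_\chi$ of singular vectors (see Definition \ref{def-sing}).

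\begin{thm}[Theorems \ref{main} and \ref{real}]\label{intro1}
Let $F=\R$ or $\C$. The space $M^\sing_\chi$ has an orthonormal basis $\{\Psi_n\}$ of joint eigenvectors for the Gaudin algebra, and in particular for $H^0,\dots,H^\ell$. An element $A$ of the Gaudin algebra with eigenvalues $a_n$ acts on smooth vectors by
\[
A\Psi=\sum_n a_n\langle\Psi,\Psi_n\rangle\Psi_n .
\]
A bounded set contains the joint eigenvalues of only finitely many $\Psi_n$. For $F=\C$, each joint eigenvalue is an oper with real monodromy.
\end{thm}

No genericity is required of the points $z_i$. The eigenvectors come from the Hecke operators $\bH_k(x)$, where $1\le k\le N-1$ and $x\in F\setminus\{z_0,\dots,z_\ell\}$. These are integral operators on a direct sum $\cH$ of $N$ spaces of singular vectors. Hecke operators over local fields go back to \cite{BK,Ko}. It is conjectured in \cite{EFK2,EFK4} that they are compact, normal and commuting, with zero common kernel.

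\begin{thm}[Theorem \ref{hecke}]\label{intro2}
Let $F$ be any local field of characteristic zero. The $\bH_k(x)$ are commuting compact normal operators on $\cH$. The adjoint of $\bH_k(x)$ is a positive multiple of $\bH_{N-k}(x)$, and $\bigcap_x\ker\bH_1(x)=0$.
\end{thm}

\begin{rem}
If $\chi=1$ and every $\pi_i$ equals $\pi_0$, then $\cH$ is the Hilbert space of half-densities on the moduli space of $\PGL_N$-bundles on $\mathbb P^1$ with flags at $z_0,\dots,z_\ell,\infty$. Theorem \ref{intro2} is then the compactness conjecture for this moduli space (see Remark \ref{compare}). The case $N=2$ is proved in \cite{EFK3}. For $N\ge3$ we know of no earlier proof, even of boundedness.
\end{rem}

The overall strategy is that of \cite{EFK3}. One writes a Hecke operator as the average of a unitary representation against a finite measure, shows that a convolution power of the measure is absolutely continuous, and studies the limit in which $x$ tends to a marked point. For $N=2$ the first step uses the fact that $\PGL_2$ acts simply transitively on generic triples of flags, which fails for $N\ge3$. We use two flags and a line instead. This is the configuration behind the rigidity of the hypergeometric equation \cite{BH}. Hecke modifications then become Darboux transformations of periodic difference operators, and the measure becomes a product of discrete Wronskians. The identity we need for these is a discrete form of Crum's \cite{Cr}, and the first order operators are whirls in the sense of \cite{LP}, up to normalization.

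The link with the Gaudin algebra is a differential equation for $\bH_1(x)$. Equations of this kind are deduced in \cite{EFK2} from the work of Beilinson and Drinfeld. We give a direct proof, close in spirit to \cite{CT}. Related integral operators for noncompact spin chains appear in \cite{DM}.

The paper has the following plan. Section \ref{pre} introduces singular vectors, the Gaudin algebra and periodic difference operators. In Section \ref{sec-hecke}, we define the Hecke operators and prove that they are bounded. Theorem \ref{intro2} is proved in Section \ref{sec-compact} and Theorem \ref{intro1} in Section \ref{sec-diag}.

\medskip
\noindent{\bf Notations.} We fix $N\ge2$ and put $X=F\setminus\{z_0,\dots,z_\ell\}$. The symbol $|\cdot|$ is the normalized absolute value of $F$, so that $|x|=x\bar x$ for $F=\C$, and $d^\times x=dx/|x|$. Norms of vectors and moduli of complex-valued functions are written $\|\cdot\|$. Induction is always normalized.

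\section{Preliminaries}\label{pre}

In this section, we define the spaces of singular vectors and the action of the Gaudin algebra on them. We then record the facts about difference operators that will be used later.

\subsection{Singular vectors}

Let $B$, $B_-$ and $T$ be the upper triangular, lower triangular and diagonal subgroups of $G$. Let $\one=(1,\dots,1)^t$, and let $P$ be the stabilizer of the line $F\one$. An element $p\in P$ has a unique representative fixing $\one$, and we write $\bar p\in\GL_{N-1}(F)$ for its action on $F^N/F\one$. The modular characters of $B$, $B_-$ and $P$ are
\[
\delta(b)=\prod_i|b_{ii}|^{N+1-2i},\qquad
\delta_-(b)=\prod_i|b_{ii}|^{2i-N-1},\qquad
\delta_P(p)=|\det\bar p|^{-1}.
\]
The groups $B_-$, $P$, $B$ have trivial intersection, and so do their Lie algebras $\mf b_-,\mf p,\mf b$ in $\mf g=\mf{pgl}_N$. A dimension count gives
\begin{equation}\label{rigid}
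\mf g\xrightarrow{\ \sim\ }\mf g/\mf b_-\oplus\mf g/\mf p\oplus\mf g/\mf b .
\end{equation}
Thus the $G$-orbit of the base point of $\cX:=G/B_-\times G/P\times G/B$ is open. Equivalently, $B$ acts simply transitively on a dense open subset $\cU$ of $G/B_-\times G/P$ containing the base point.

We have $\pi_0=\Ind_{B_-}^G1$ and $\pi_1=\Ind_P^G\sigma$. Put
\[
E=\sigma\otimes\pi_2\otimes\cdots\otimes\pi_\ell,\qquad G'=\GL_{N-1}(F)\times G^{\ell-1},
\]
so that $E$ is an irreducible unitary representation of $G'$. A \emph{section} is a function $f:G\times G\to E$ such that
\[
f(a_0b,a_1p)=\delta_-(b)^{-1/2}\delta_P(p)^{-1/2}\sigma(\bar p)^{-1}f(a_0,a_1),\qquad b\in B_-,\ p\in P.
\]
We regard it as a section of a Hilbert bundle over $G/B_-\times G/P$. Then $M$ is the space of square integrable sections, with inner product $\langle\cdot,\cdot\rangle_M$. The group $G^{\ell+1}$ acts on sections: the first two factors act by left translation and the others act on $E$. We embed $G$ diagonally.

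\begin{defn}\label{def-sing}
Let $\chi$ be a unitary character of $T$, extended to $B$. The space $M^\sing_\chi$ consists of the sections $\Psi$ over $\cU$ such that $b\Psi=\delta(b)^{-1/2}\chi(b)\Psi$ for all $b\in B$. Evaluation at $o:=(1,1)$ identifies it with the Hilbert space $E$.
\end{defn}

These sections are the invariants in the tensor product of $M$ with a unitary principal series, which one should think of as placed at $\infty$.

\subsection{The space $\cH$}

Let $\omega(t)=\sum_{i=2}^NE_{i,i-1}+tE_{1,N}$ and $w=\omega(1)$. For $0\le k\le N$,
\[
\omega(t)^k=w^k\,\diag(1_{N-k},\,t1_k).
\]
Let $I$ be the group of elements of $\PGL_N(F(t))$ that are regular at $\infty$ with value in $B$. It is normalized by $\omega(t)$. For $h=h'\omega(t)^k$ with $h'\in I$, let $h_\infty$ be the diagonal part of $h'(\infty)$ multiplied on the right by $w^k$. The map $h\mapsto h_\infty$ is a homomorphism to the group $\widetilde T$ generated by $T$ and $w$. Let $\cG$ be the group of all such $h$ that are regular at $z_0,\dots,z_\ell$. It contains $B$ and the elements $\omega_x:=\omega(t-x)$ for $x\in X$.

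Let $\tau=\Ind_T^{\widetilde T}\chi^{-1}$. It is an orthogonal sum of lines $\tau_c=\tau(w^c)\tau_0$, $c\in\Z/N\Z$, where $T$ acts on $\tau_0$ by $\chi^{-1}$. From now on, sections take values in $\tau\otimes E$. The group $\cG$ acts on them by
\[
\varrho(h)=\tau(h_\infty)\otimes\big(h(z_0),\dots,h(z_\ell)\big).
\]
Let $\cH$ be the space of sections $\Psi$ over $\cU$ with $\varrho(b)\Psi=\delta(b)^{-1/2}\Psi$ for all $b\in B$. Evaluation at $o$ gives
\[
\cH=\tau\otimes E=\bigoplus_{c\in\Z/N\Z}\cH_c,\qquad \cH_c=\tau_c\otimes E,\qquad \cH_0=M^\sing_\chi .
\]
For $g\in\cG$ with $g(0)\in B_-$ and $g(1)\in P$, define a unitary operator on $\tau\otimes E$ by
\[
\rho(g)=\tau(g_\infty)\otimes\sigma\big(\ov{g(1)}\big)\otimes\pi_2(g(z_2))\otimes\cdots\otimes\pi_\ell(g(z_\ell)).
\]
For such $g$ and any section $f$,
\begin{equation}\label{at-o}
(\varrho(g)f)(o)=\delta_-(g(0))^{1/2}\,\delta_P(g(1))^{1/2}\,\rho(g)f(o).
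\end{equation}

Normalize the left Haar measure $db$ on $B$ so that $\|f\|_M^2=\int_B\|(\varrho(b^{-1})f)(o)\|^2db$. The measure $d^\natural b=\delta(b)^{1/2}db$ is invariant under inversion, and
\begin{equation}\label{semi}
d^\natural(b_0bb_1)=\delta(b_0)^{1/2}\delta(b_1)^{-1/2}\,d^\natural b .
\end{equation}
For a continuous section $f$ with compact support in $\cU$, put $f^\natural=\int_B\varrho(b)f\,d^\natural b$. Then $f^\natural\in\cH$, every element of $\cH$ has this form, and
\begin{equation}\label{pairing}
\langle\Psi,f\rangle_M=\langle\Psi,f^\natural\rangle\qquad\text{for }\Psi\in\cH .
\end{equation}

\subsection{The Gaudin algebra}

In this subsection, $F=\R$ or $\C$. The matrix units $E_{ab}$ act on smooth vectors through $\mf g$. For $F=\C$ they act by holomorphic derivatives, and $\partial=\partial/\partial x$ is the holomorphic derivative. Put
\[
L_{ab}=\delta_{ab}\,\partial+\sum_{j=0}^\ell\frac{E_{ab}^{(j)}}{x-z_j},\qquad
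\cD=\sum_{s\in S_N}\mathrm{sgn}(s)\,L_{1,s(1)}\cdots L_{N,s(N)}=\sum_{r=0}^NT_r(x)\,\partial^{N-r}.
\]
Here $T_0=1$, and $T_r(x)$ is a rational function with poles of order at most $r$ at the $z_j$. The coefficients of the partial fraction expansions of the $T_r(x)$ commute with each other and with the diagonal action of $G$ \cite{Ta,MTV1}. They generate the Gaudin algebra $\cA$. (Our $\cD$ differs from the operator of these papers by the automorphism $E_{ab}\mapsto-E_{ba}$.) The residue of $T_2(x)$ at $z_i$ is $-H^i$.

For $A\in\cA$, let $\bar A$ be obtained by conjugating scalars and, if $F=\C$, by replacing holomorphic derivatives with antiholomorphic ones. Let $\iota$ be the antipode of $U(\mf g)^{\otimes(\ell+1)}$. The formal adjoint of $A$ on $M$ is $A^*=\ov{\iota(A)}$.

Invariance under the longest permutation shows that $\cD$ is unchanged when the factors in each product are written in reverse order. Hence the anti-automorphism that extends $\iota$ by $x\mapsto x$, $\partial\mapsto-\partial$ sends $\cD$ to $(-1)^N\cD$. In other words,
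\begin{equation}\label{antipode}
\sum_r\iota(T_r(x))\,\partial^{N-r}=\cD^\dagger:=\sum_r(-1)^r\partial^{N-r}\circ T_r(x).
\end{equation}
In particular, $\cA^*=\bar\cA$. For $F=\R$ we have $\bar\cA=\cA$.

Let $E^\infty$ be the space of smooth vectors for $G'$, and let $\cH^\infty=\tau\otimes E^\infty$. Its elements are smooth sections with values in $\tau\otimes E^\infty$. Since $\cA$ and $\bar\cA$ commute with $B$, they act on $\cH^\infty$ and commute with $f\mapsto f^\natural$. By \eqref{pairing}, $A^*$ is also the formal adjoint of $A$ on $\cH^\infty$. For $\Psi\in\cH$ and $\Psi'\in\cH^\infty$, we set $\langle A\Psi,\Psi'\rangle:=\langle\Psi,A^*\Psi'\rangle$.

\begin{defn}
A nonzero $\Psi\in\cH$ is an \emph{eigenvector} of $A$ with eigenvalue $a$ if $\langle A\Psi,\Psi'\rangle=a\langle\Psi,\Psi'\rangle$ for all $\Psi'\in\cH^\infty$. The \emph{oper} $\cD_\Psi$ of a joint eigenvector of $\cA$ is the scalar differential operator obtained from $\cD$ by replacing each $T_r(x)$ with its eigenvalue.
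\end{defn}

Thus the eigenvalue equation is understood in the sense of distributions, as in \cite{EFK3}.

\subsection{Periodic difference operators}

For $x\in F^\times$, let $\cV_x$ be the space of sequences $(v_i)_{i\in\Z}$ in $F$ with $v_{i-N}=xv_i$. We identify it with $F^N$ by $v\mapsto(v_1,\dots,v_N)^t$, so that $\one\in\cV_1$ is the constant sequence. A difference operator
\[
(gf)_i=\sum_{r=0}^kc_r(i)f_{i-r}
\]
with $N$-periodic coefficients acts on $\cV_t$ by the matrix $g(t)=\sum_r\diag(c_r)\,\omega(t)^r$. The matrix $g(0)$ is lower triangular with diagonal $c_0$. As $t\to\infty$, the matrix $g(t)\omega(t)^{-k}$ tends to an upper triangular matrix with diagonal $c_k$.

For sequences $f^1,\dots,f^r$, put
\[
W_i(f^1,\dots,f^r)=\det\big(f^b_{i-r+a}\big)_{a,b=1}^r,\qquad
\Delta(f^1,\dots,f^r)=\prod_{i=1}^N|W_i(f^1,\dots,f^r)|.
\]
Let $V=(v^1,\dots,v^k)$, where $v^a\in\cV_{x_a}$ and $x_a\ne0,1$. Define
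\[
\Phi(V)=\big(\Delta(V)\,\Delta(V,\one)\big)^{-1/2}.
\]
We call $V$ \emph{generic} if $\Phi(V)<\infty$. In that case
\[
(g_Vf)_i=W_i(V,f)/W_i(V,\one)
\]
is the unique difference operator of the above form that kills $V$ and fixes $\one$. Its extreme coefficients are
\begin{equation}\label{extreme}
c_0(i)=\frac{W_{i-1}(V)}{W_i(V,\one)},\qquad c_k(i)=\frac{(-1)^kW_i(V)}{W_i(V,\one)} .
\end{equation}
The polynomial $\det g_V(t)$ has degree $k$ and roots $x_1,\dots,x_k$. Hence
\begin{equation}\label{det}
|\det g_V(t)|=\frac{\Delta(V)}{\Delta(V,\one)}\prod_{a=1}^k|t-x_a| .
\end{equation}

\begin{lem}\label{crum}
Let $V$ be generic, let $y\notin\{0,1,x_1,\dots,x_k\}$, and let $V'$ be an $l$-tuple in $\cV_y$. Then
\[
\Phi(V)\,\Phi(g_VV')\,|\det g_V(y)|^l=c\,\Phi(V,V'),
\]
where $c>0$ does not depend on $V$ or $V'$. If $g_VV'$ is generic, then $g_{g_VV'}\,g_V=g_{(V,V')}$.
\end{lem}

\begin{proof}
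In the determinant $W_i(V,f^1,\dots,f^r)$, replace each of the last $r$ rows by the combination of rows prescribed by $g_V$. The result is block triangular, and so
\[
c_0(i)\cdots c_0(i-r+1)\,W_i(V,f^1,\dots,f^r)=W_{i-r}(V)\,W_i(g_Vf^1,\dots,g_Vf^r).
\]
Put $d=\Delta(V)/\Delta(V,\one)$, and write $\sim$ for equality up to a positive constant. Since $W_{i-N}(V)=x_1\cdots x_kW_i(V)$, the product over $i=1,\dots,N$ gives
\[
\Delta(g_Vf^1,\dots,g_Vf^r)\sim d^{\,r}\Delta(V,f^1,\dots,f^r)/\Delta(V).
\]
Apply this to $V'$ and to $(V',\one)$, using $g_V\one=\one$. We get
\[
\Phi(g_VV')\sim d^{-l-1/2}\Delta(V)\,\Phi(V,V')=d^{-l}\,\Phi(V)^{-1}\Phi(V,V').
\]
By \eqref{det}, this is the first assertion. The second holds because both operators have order $k+l$, kill $V$ and $V'$, and fix $\one$.
\end{proof}

\section{Hecke operators}\label{sec-hecke}

In this section, we define the Hecke operators, express them as averages of the unitary operators $\rho(g_V)^{-1}$, and prove that the averaging measure is finite. Throughout, $1\le k\le N-1$.

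\subsection{Definition and an explicit formula}

Use blocks of sizes $N-k$ and $k$. Let $U_k\subset B$ be the group of matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$, with Haar measure $du$, and let $B_k\subset B$ be the block diagonal subgroup. For $x\in X$ and $\Psi\in\cH$, the \emph{Hecke operator} is defined by
\begin{equation}\label{def-hecke}
\bH_k(x)\Psi=\int_{U_k}\varrho(u\,\omega_x^{-k})\Psi\,du .
\end{equation}

\begin{lem}\label{coset}
\begin{enumerate}
\item[\rm(i)] Every element of $\cY_k:=B\omega_x^{-k}B$ is uniquely of the form $y=u\omega_x^{-k}b$ with $u\in U_k$ and $b\in B$. The measure $dy=du\,d^\natural b$ satisfies $d(b_0yb_1)=\delta(b_0)^{1/2}\delta(b_1)^{-1/2}dy$.
\item[\rm(ii)] If \eqref{def-hecke} converges absolutely at $o$, then it converges absolutely at every point of $\cU$, with a locally uniform bound, and it defines an element of $\cH$.
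\end{enumerate}
\end{lem}

\begin{proof}
We have $B=U_kB_k$. For $b\in B_k$, the element $b'=\omega_x^kb\,\omega_x^{-k}$ is obtained by exchanging the two diagonal blocks of $b$, so it lies in $B$. Let $\delta_k(b)$ be the modulus of conjugation by $b$ on $U_k$. Then
\[
b\,u\,\omega_x^{-k}=(bub^{-1})\,\omega_x^{-k}\,b',\qquad \delta_k(b)\,\delta(b')^{1/2}=\delta(b)^{1/2}.
\]
These identities and \eqref{semi} give the factorization and the transformation rule in (i). They also show that $\varrho(b)$ multiplies the integral \eqref{def-hecke} by $\delta(b)^{-1/2}$ for all $b\in B$, and that the same holds for the integral of the norms. This gives (ii). The factorization is unique because $\omega_x^ku\,\omega_x^{-k}$ depends on $t$ unless $u=1$.
\end{proof}

Let $V_u$ be the $k$-tuple in $\cV_x$ formed by the last $k$ columns of $u\in U_k$. These tuples parametrize the big cell of the Grassmannian $\Gr_k(\cV_x)$, and $V_u$ is generic for $u$ outside a hypersurface. A change of basis $m\in\GL_k(F)$ in a tuple $V$ preserves $g_V$ and multiplies $\Phi(V)$ by $|\det m|^{-N}$. Hence $\Phi$ defines a density $\Phi(V)\,dV$ on $\Gr_k(\cV_x)$, equal to $\Phi(V_u)\,du$ on the big cell. Under a linear map $a$ of $F^N$, the volume element $dV$ is multiplied by $|\det a|^k$.

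\begin{prop}\label{formula}
Under the identification $\cH=\tau\otimes E$,
\[
\bH_k(x)=|x|^{k(N-1)/2}\,|1-x|^{k/2}\int_{\Gr_k(\cV_x)}\rho(g_V)^{-1}\,\Phi(V)\,dV .
\]
\end{prop}

\begin{proof}
Let $V=V_u$ be generic, and put $b=g_V(t)\,u\,\omega_x^{-k}$. The last $k$ columns of $g_V(t)u$ vanish at $t=x$, so $b$ is polynomial in $t$. As $t\to\infty$, we have $\omega(t)^ku\,\omega_x^{-k}\to1$. Hence $b$ is a constant upper triangular matrix with diagonal $c_k$, and
\begin{equation}\label{factor}
g_V=b\,\omega_x^k\,u^{-1}.
\end{equation}
By \eqref{at-o}, the integrand of \eqref{def-hecke} at $o$ is
\[
\big(\delta(b)\,\delta_-(g_V(0))\,\delta_P(g_V(1))\big)^{-1/2}\rho(g_V)^{-1}\Psi(o).
\]
We have $W_N(V)=1$ and $W_0(V)=x^k$. So \eqref{extreme} and \eqref{det} give
\[
\delta(b)\,\delta_-(g_V(0))=\prod_{i=1}^N\left|\frac{W_i(V)}{W_{i-1}(V)}\right|^{N+1-2i}=\frac{\Delta(V)^2}{|x|^{k(N-1)}},\qquad
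\delta_P(g_V(1))=\frac{\Delta(V,\one)}{|1-x|^k\Delta(V)} .
\]
The formula follows.
\end{proof}

For $k=1$, take $v\in\cV_x$ with $v_N=1$, and put $s_i=v_{i-1}/v_i$. Then $s_1\cdots s_N=x$ and
\begin{equation}\label{whirl}
(g_vf)_i=\frac{f_{i-1}-s_if_i}{1-s_i},\qquad
\Phi(v)\,dv\,d^\times x=\prod_{i=1}^N\frac{d^\times s_i}{|1-s_i|^{1/2}} .
\end{equation}

\begin{rem}\label{compare}
Suppose that $\chi=1$ and that $\sigma,\pi_2,\dots,\pi_\ell$ are the spaces of half-densities on the flag varieties, which are irreducible. Then $\cH_0$ is the space of square integrable half-densities on the space of flags at $z_0,\dots,z_\ell,\infty$ in the trivial bundle, modulo $G$. The moduli space of parabolic $\PGL_N$-bundles has $N$ components. They are identified with one another by the modification $\omega$ at $\infty$, and they correspond to the summands $\cH_c$.

The loop $\omega_x^ku^{-1}$ is the Hecke modification at $x$ along $V_u$, followed by this identification. The operator of \cite{EFK2,EFK4} for a fundamental coweight is the integral over these modifications, and its integrand is turned into a density by an algebraic isomorphism of line bundles. On the product of the affine space $U_k$ with flag varieties, such an isomorphism is unique up to a constant. So that operator is \eqref{def-hecke}, up to a positive factor depending on $x$. The operators for the other dominant coweights are products of the fundamental ones, up to such factors, since convolution varieties are crepant resolutions of Schubert varieties. For $N=2$, Proposition \ref{formula} gives the measure $|x(1-x)|^{1/2}|v(v-1)(v-x)|^{-1/2}dv$ of \cite{EFK3}.
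\end{rem}

\subsection{Convergence}

The density $\Phi$ is singular along $2N$ hypersurfaces. To control the singularities, we split the point $x$ into $k$ distinct points, where Lemma \ref{crum} applies.

\begin{prop}\label{finite}
For every $x\in F\setminus\{0,1\}$, the mass
\[
I_k(x)=\int_{\Gr_k(\cV_x)}\Phi(V)\,dV
\]
is finite. As an element of $L^1(\Gr_k(F^N))$, the density $\Phi(V)\,dV$ depends continuously on $x$. Consequently, $\bH_k(x)$ is bounded and strongly continuous in $x\in X$.
\end{prop}

\begin{proof}
\emph{Step 1.} By \eqref{whirl}, for $0<\ep<1/2$,
\begin{equation}\label{mellin}
\int I_1(x)\,|x|^\ep\,d^\times x=\left(\int\frac{|s|^\ep\,d^\times s}{|1-s|^{1/2}}\right)^N<\infty .
\end{equation}
So $I_1(x)$ is finite for almost every $x$. Call $\bx=(x_1,\dots,x_k)\in(F\setminus\{0,1\})^k$ \emph{good} if the $x_a$ are distinct and all $I_1(x_a)$ are finite. Good tuples are dense. For good $\bx$, Lemma \ref{crum} with $l=1$ and induction on $k$ show that $\Phi(v^1,\dots,v^k)$ is integrable over $\prod_a\Gr_1(\cV_{x_a})$.

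For any $\bx$ and any $g\in\GL_N(F)$, let $v^a\in\cV_{x_a}$ be the column of $g^{-1}$ with index $N-k+a$. Put $V=(v^1,\dots,v^k)$ and $\Phi_\bx(g)=\Phi(V)$. The map $g\mapsto V$ is a submersion, so $\Phi_\bx$ is locally integrable on $\GL_N(F)$ when $\bx$ is good. Since the Grassmannian is compact, finiteness of $I_k(x)$ will follow once we prove the same for $\bx=(x,\dots,x)$.

\emph{Step 2.} We express all the $\Phi_\bx$ through one function that does not depend on $\bx$. For $e\in\{0,1\}$, let $R_e$ be the space of polynomial row vectors $\xi(t)$ whose first $N-k$ entries have degree at most $e$ and whose last $k$ entries have degree at most $e-1$. Its dimension is $(e+1)N-k$. Let $\xi^\infty$ be the row formed by the coefficients of $t^e$ in the first $N-k$ entries and of $t^{e-1}$ in the last $k$ entries.

Let $1\le i\le N$ and $n\in\{k,k+1\}$. Take $e=0$ if $i\ge n$, and $e=1$ otherwise. For $a_0,a_1,a_\infty\in\GL_N(F)$, consider the following $(e+1)N-k$ linear forms in $\xi\in R_e$:
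\begin{itemize}
\item the last $N-i$ entries of $\xi(0)a_0$;
\item the first $eN+i-n$ entries of $\xi^\infty a_\infty$;
\item the number $\xi(1)a_1\one$, if $n=k+1$.
\end{itemize}
Let $\theta_{i,n}(a_0,a_1,a_\infty)$ be their determinant in a fixed basis of $R_e$, and put $\Theta=\prod_{i,n}|\theta_{i,n}|^{-1/2}$. Right multiplication by matrices representing elements of $B_-\times P\times B$ multiplies $\Theta$ by a positive character. So it makes sense to say that $\Theta$ is integrable near a point of $\cX$.

Put $\varphi_\bx(t)=\diag(1,\dots,1,t-x_1,\dots,t-x_k)$. We claim that
\begin{equation}\label{theta}
\Phi_\bx(g)=c(\bx,g)\,\Theta\big(\varphi_\bx(0)g,\ \varphi_\bx(1)g,\ g\big)
\end{equation}
for a positive continuous function $c$.

Let $Z_e$ be the space of sequences indexed by $1-eN,\dots,N$. A row $r(t)=\sum_{m=0}^er_mt^m$ defines the linear form $f\mapsto\sum_{m,j}r_{m,j}f_{j-mN}$ on $Z_e$. Its value on $v\in\cV_y$ is $r(y)v$. The rows $r=\xi\varphi_\bx g$ with $\xi\in R_e$ therefore kill $v^1,\dots,v^k$. By a dimension count, they form the whole annihilator of these vectors. Hence, for any $(e+1)N-k$ vectors $\zeta_j\in Z_e$, the determinant of the forms $\xi\mapsto r(\zeta_j)$ equals $\det(v^1,\dots,v^k,\zeta_1,\zeta_2,\dots)$ times a nonzero continuous function of $(\bx,g)$.

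Take for the $\zeta_j$ the coordinate vectors with indices outside $\{i-n+1,\dots,i\}$, together with $\one$ if $n=k+1$. The forms $r(\zeta_j)$ are then the ones listed above, because the coefficient of $t^e$ in $r$ is $\xi^\infty g$. The second determinant is $\pm W_i(V)$ for $n=k$ and $\pm W_i(V,\one)$ for $n=k+1$. This proves \eqref{theta}.

\emph{Step 3.} Let $p_\bx(g)\in\cX$ be the point represented by the triple in \eqref{theta}. By \eqref{rigid}, $p_\bx$ is a submersion onto the translate of the open orbit by $(\varphi_\bx(0),\varphi_\bx(1),1)$. So $\Phi_\bx$ is integrable near $g$ if and only if $\Theta$ is integrable near $p_\bx(g)$.

Fix $\bx$ and $g$. Since the orbit is open, $p_\bx(g)$ lies in the image of $p_{\bx'}$ for every $\bx'$ close to $\bx$. Choose $\bx'$ good. Then $\Theta$ is integrable near $p_\bx(g)$ by Step 1, and so $\Phi_\bx$ is integrable near $g$. This proves finiteness. Continuity in $L^1$ follows from \eqref{theta}, since translation is continuous on locally integrable functions. The last assertion now follows from Proposition \ref{formula} and dominated convergence.
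\end{proof}

\section{Compactness and the spectral decomposition}\label{sec-compact}

In this section, we prove Theorem \ref{intro2}. The field $F$ is any local field of characteristic zero.

\begin{prop}\label{commute}
The operators $\bH_k(x)$ commute with each other, and $\bH_k(x)^*$ is a positive multiple of $\bH_{N-k}(x)$.
\end{prop}

\begin{proof}
Let $x\ne y$. By Proposition \ref{formula}, $\bH_k(x)\bH_l(y)$ is an integral of $\rho(g_{V''}g_V)^{-1}$ over $V\in\Gr_k(\cV_x)$ and $V''\in\Gr_l(\cV_y)$. Substitute $V''=g_VV'$, which is a linear change of variable in $\cV_y$. Lemma \ref{crum} gives
\[
\bH_k(x)\bH_l(y)=c\iint\rho(g_{(V,V')})^{-1}\,\Phi(V,V')\,dV\,dV'
\]
for a constant $c>0$. The product in the other order is given by the same integral, with some constant $c'$. The measures defining the two products have the same finite nonzero mass, so $c=c'$. The case $x=y$ follows by strong continuity.

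Let $f$ and $f'$ be continuous sections with compact support in $\cU$. By \eqref{pairing},
\[
\langle\bH_k(x)f^\natural,f'^\natural\rangle=\int_{\cY_k}\langle\varrho(y)f,f'\rangle_M\,dy .
\]
Absolute convergence follows from Proposition \ref{finite}, applied to the scalar sections $\|f\|$ and $\|f'\|$. Since $\omega_x^N$ is a scalar matrix, inversion maps $\cY_k$ onto $\cY_{N-k}$. It preserves the transformation rule of Lemma \ref{coset}(i). As $B\times B$ acts transitively on $\cY_{N-k}$, this rule determines the measure up to a positive factor. The assertion on adjoints follows because $\varrho$ is unitary.
\end{proof}

We use the following theorem of Harish-Chandra \cite{HC} and Bernstein \cite{Be}. In an irreducible unitary representation of a reductive group over $F$, every integrable function on the group acts by a compact operator.

\begin{prop}\label{compact}
The operator $\bH_k(x)$ is compact for every $x\in X$.
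\end{prop}

\begin{proof}
Let $Y\subset U_k$ be the Zariski open set of those $u$ for which $V_u$ is generic. For $u\in Y$ and $g=g_{V_u}$, put
\[
\gamma(u)=\big(\ov{g(1)},g(z_2),\dots,g(z_\ell)\big)\in G'.
\]
Work for the moment over an algebraic closure of $F$. The set $\gamma(Y)^{-1}\gamma(Y)$ is the image of an irreducible variety, contains $1$, and is stable under inversion. By \cite[Proposition 2.2]{Bo}, it generates a closed connected subgroup $G''$, and $G''=(\gamma(Y)^{-1}\gamma(Y))^r$ for some $r$. We claim that $G''=G'$.

Let $\mf a$ be the Lie algebra of $\mf g$-valued rational functions $\eta(t)$ with no pole except at $x$ such that
\[
\eta(0)\in\mf b_-,\qquad\eta(1)\in\mf p,\qquad\eta(\infty)\in\mf b .
\]
Let $\mf a_n$ consist of those whose pole has order at most $n$. By \eqref{rigid}, every polar part at $x$ belongs to exactly one element of $\mf a$. So $\mf a_0=0$, and the leading coefficient identifies $\mf a_n/\mf a_{n-1}$ with $\mf g$ for $n\ge1$. Since $[\mf g,\mf g]=\mf g$, the subspace $\mf a_1$ generates $\mf a$. By interpolation, evaluation at $z_1,\dots,z_\ell$ maps $\mf a$ onto $\mathrm{Lie}\,G'$.

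Differentiating \eqref{factor} along a tangent vector $\dot u$ gives
\[
g^{-1}\dot g=u\,\omega_x^{-k}(b^{-1}\dot b)\,\omega_x^k\,u^{-1}-\dot uu^{-1}.
\]
The space $\omega_x^{-k}\mf b\,\omega_x^k$ is the sum of $\mathrm{Lie}\,B_k$ and of $(t-x)^{-1}$ times the lower left block. Hence $g^{-1}\dot g\in\mf a_1$, and its residue lies in $\Hom(F^N/V,V)$, where $V$ is the span of $V_u$. Its value at $\infty$ shows that it is nonzero when $\dot u\ne0$. Since $\mf a_0=0$, the residues fill $\Hom(F^N/V,V)$ by a dimension count. As $u$ ranges over the Zariski dense set $Y$, these spaces span $\mf g$. So the elements $g^{-1}\dot g$ span $\mf a_1$. Their images lie in $\mathrm{Lie}\,G''$, and the claim follows.

The map
\[
Y^{2r}\to G',\qquad(u_1,u_1',\dots,u_r,u_r')\mapsto\prod_{a=1}^r\gamma(u_a)^{-1}\gamma(u_a')
\]
is therefore dominant. In characteristic zero, it is a submersion outside a proper subvariety. Hence on $F$-points it takes absolutely continuous finite measures to absolutely continuous finite measures.

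The operator $(\bH_k(x)\bH_k(x)^*)^r$ preserves each $\cH_c\cong E$. By Propositions \ref{formula} and \ref{finite}, it acts there as the integral of the representation $E$ against the image of such a measure; the factor $\tau$ only contributes a function of modulus one. So this operator is compact. By the spectral theorem, $\bH_k(x)\bH_k(x)^*$ is compact, and hence so is $\bH_k(x)$.
\end{proof}

It remains to show that no vector is killed by all the Hecke operators. Put
\[
K(x)=|x|^{-(N-1)/2}|1-x|^{-1/2}\,\bH_1(x),
\]
so that $\|K(x)\|\le I_1(x)$.

\begin{lem}\label{limit}
There are a constant $c_F>0$ and a unitary operator $S$ on $\cH$ such that, in the strong topology,
\[
\lim_{\ep\downarrow0}\ \ep^N\int K(x)\,|x|^\ep\,d^\times x=c_F^N\,S .
\]
\end{lem}

\begin{proof}
By \eqref{whirl}, the expression under the limit is the integral of $\rho(g_v)^{-1}$ against the product of the measures $\ep|s_i|^\ep|1-s_i|^{-1/2}d^\times s_i$. The mass of each of them tends to a constant $c_F>0$, and its mass outside any neighborhood of $0$ tends to zero. As all $s_i\to0$, the operator $\rho(g_v)$ tends strongly to the unitary operator
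\[
\tau(w)\otimes\sigma(\bar w)\otimes\pi_2(\omega(z_2))\otimes\cdots\otimes\pi_\ell(\omega(z_\ell)).
\]
Take $S$ to be its inverse.
\end{proof}

\begin{thm}\label{hecke}
The operators $\bH_k(x)$, for $1\le k\le N-1$ and $x\in X$, are commuting compact normal operators, and $\bH_k(x)^*$ is a positive multiple of $\bH_{N-k}(x)$. Moreover, $\bigcap_x\ker\bH_1(x)=0$. The space $\cH$ is the orthogonal direct sum of their joint eigenspaces, each of which is finite-dimensional.
\end{thm}

\begin{proof}
The first sentence follows from Propositions \ref{commute} and \ref{compact}, and the second from Lemma \ref{limit}. The third is the spectral theorem for a commuting family of compact normal operators with zero common kernel.
\end{proof}

\section{Diagonalization of the Gaudin Hamiltonians}\label{sec-diag}

In this section, $F=\R$ or $\C$. We show that the eigenvectors of Theorem \ref{hecke} are eigenvectors of the Gaudin algebra, and we describe the eigenvalues.

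Let $\Psi\in\cH$ be a joint eigenvector of the Hecke operators, and write $\bH_1(x)\Psi=\beta(x)\Psi$. The function $\beta$ is continuous on $X$. Its derivatives are taken in the sense of distributions.

\begin{prop}\label{oper}
For every $\Psi'\in\cH^\infty$,
\begin{equation}\label{oper-eq}
\sum_{r=0}^N\langle T_r(x)\Psi,\Psi'\rangle\,\partial^{N-r}\beta(x)=0\qquad\text{on }X.
\end{equation}
For $F=\C$, the same holds with $\ov{T_r(x)}$ and $\bar\partial$ in place of $T_r(x)$ and $\partial$.
\end{prop}

\begin{proof}
Regard $\Psi$ as a section defined almost everywhere on $G/B_-\times G/P$. Put $h_{u,x}=u\omega_x^{-1}$ for $u\in U_1$. By Lemma \ref{coset}(ii) and Proposition \ref{finite}, the norm of $\varrho(h_{u,x})\Psi$ is integrable over $U_1\times C$ for every compact $C\subset\cU$, locally uniformly in $x$. So, for each $x$ and almost every $u$, the section $\Psi$ is locally integrable on $h_{u,x}^{-1}\cU$. This then holds for every $u$, because a point of $h_{u,x}^{-1}\cU$ lies in $h_{u',x}^{-1}\cU$ for all $u'$ near $u$.

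Fix $u$. By the above, $\phi=\varrho(\omega_x^{-1})\Psi$ is a distribution on $X\times u^{-1}\cU$. The section $\Psi$ is invariant under the unipotent radical of $B$. Hence it is killed by $\sum_jE_{1,b+1}^{(j)}$ for $1\le b<N$, on the open set where it is locally integrable. We have
\[
\omega_x^{-1}E_{1,b+1}\,\omega_x=\frac{E_{N,b}}{t-x},\qquad
(\partial\,\omega_x^{-1})\,\omega_x=\frac{E_{N,N}}{t-x} .
\]
The first identity gives $L_{Nb}\,\phi=0$ for $b<N$, and the second gives $L_{NN}\,\phi=0$. Every term of $\cD$ ends with one of these factors, so $\cD\phi=0$. Since $\cD$ commutes with $G$, we obtain
\[
\cD\,\varrho(h_{u,x})\Psi=0\qquad\text{on }X\times\cU .
\]

Pair this equation with a compactly supported smooth test section, and integrate over $u$. Fubini's theorem applies by the estimate at the start of the proof, and it gives $\cD(\beta\Psi)=0$ on $X\times\cU$. Every $\Psi'\in\cH^\infty$ equals $f^\natural$ for a smooth section $f$ with compact support in $\cU$ and values in $\tau\otimes E^\infty$. So \eqref{oper-eq} follows from \eqref{pairing}. The antiholomorphic case has the same proof.
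\end{proof}

The next lemma shows that $\beta$ satisfies no equation of lower order. Put
\[
\vartheta=x\partial,\qquad \tilde\beta(x)=|x|^{-(N-1)/2}\beta(x).
\]

\begin{lem}\label{order}
Let $D\subset\C$ be a disc centered at $0$ whose closure contains none of $z_1,\dots,z_\ell$. Let $r_0,\dots,r_n$ be bounded holomorphic functions on $D$, not all zero, such that $\sum_jr_j\vartheta^j\tilde\beta=0$ on $D\cap X$. Then:
\begin{enumerate}
\item[\rm(i)] $n\ge N$.
\item[\rm(ii)] If $n=N$ and $r_N=1$, then
\[
\int_{D\cap X}\|\tilde\beta(x)\|\,|x|^{1/4}\,d^\times x\ge C^{-1},
\]
where $C$ depends only on $N$, $F$, $D$ and an upper bound for the $r_j$ on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
After dividing by a power of $x$, we may assume that the polynomial $p(s)=\sum_jr_j(0)s^j$ is nonzero. Fix a smooth function $\eta$ on $F$ with compact support in $D$ that equals $1$ near $0$. For $0<\ep<1/8$, put
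\[
m(\ep)=\int\tilde\beta(x)\,\eta(x)\,|x|^\ep\,d^\times x .
\]
The eigenvalue of $K(x)$ on $\Psi$ is $|1-x|^{-1/2}\tilde\beta(x)$, and it is bounded by $I_1(x)$. Moreover,
\[
\big(|1-x|^{1/2}\eta(x)-1\big)|x|^\ep=O(|x|^{1/4})
\]
uniformly in $x$ and $\ep$. So \eqref{mellin} and Lemma \ref{limit} give
\begin{equation}\label{pole}
\lim_{\ep\downarrow0}\ep^N\|m(\ep)\|=c_F^N .
\end{equation}

Now pair the differential equation with $\eta(x)|x|^\ep d^\times x$ and integrate by parts. To justify this at $0$, insert the cutoffs $1-\eta(x/\lambda)$ and let $\lambda\to0$. Their $\vartheta$-derivatives are uniformly bounded, and $\tilde\beta\,|x|^\ep$ is integrable for $d^\times x$ on $D\cap X$, so dominated convergence applies. Since $\vartheta|x|^\ep=\ep|x|^\ep$, we get
\[
p(-\ep)\,m(\ep)=\int\tilde\beta\,e_\ep\,d^\times x,\qquad
e_\ep=p(-\ep)\,\eta|x|^\ep-\sum_j(-\vartheta)^j\big(r_j\eta|x|^\ep\big).
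\]
The function $e_\ep$ is supported in $D$ and satisfies $\|e_\ep(x)\|\le C'|x|^{1/4}$, where $C'$ depends only on $n$, $\eta$ and a bound for the $r_j$. Hence $p(-\ep)m(\ep)$ is bounded as $\ep\to0$. By \eqref{pole}, $s^N$ divides $p(s)$, which proves (i). In case (ii), it follows that $p(s)=s^N$, and the inequality follows from \eqref{pole}.
\end{proof}

We measure the size of an oper by the coefficients of its partial fraction expansion. These are the eigenvalues of a fixed finite set of generators of $\cA$.

\begin{thm}\label{main}
The space $M^\sing_\chi$ has an orthonormal basis $\{\Psi_n\}$ of joint eigenvectors of $\cA$ and $\bar\cA$. If $A\in\cA$ has eigenvalue $a_n$ on $\Psi_n$, then $A^*$ has eigenvalue $\bar a_n$, and
\[
A\Psi=\sum_na_n\langle\Psi,\Psi_n\rangle\Psi_n
\]
for every smooth vector $\Psi$. Any bounded set of opers contains $\cD_{\Psi_n}$ for only finitely many $n$.
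\end{thm}

\begin{proof}
Let $\Psi$ be a joint eigenvector of the Hecke operators, with $\beta$ as above. Multiplying \eqref{oper-eq} by $x^N|x|^{-(N-1)/2}$ turns it into an equation
\begin{equation}\label{euler}
\sum_{j=0}^Nr_j\,\vartheta^j\tilde\beta=0,\qquad r_N=\langle\Psi,\Psi'\rangle .
\end{equation}
The $r_j$ are rational and regular at $0$, because $T_r$ has a pole of order at most $r$ there.

If $\langle\Psi,\Psi'\rangle=0$, then all the $r_j$ vanish by Lemma \ref{order}(i), and so $\langle T_r(x)\Psi,\Psi'\rangle=0$ for all $r$. Thus the linear form $\langle T_r(x)\Psi,\cdot\rangle$ on $\cH^\infty$ is a multiple of $\langle\Psi,\cdot\rangle$. This means that $\Psi$ is a joint eigenvector of $\cA$. Moreover $\cD_\Psi\beta=0$. By Lemma \ref{order}(i), $\cD_\Psi$ is the only monic operator of order $N$ with rational coefficients that kills $\beta$. For $F=\C$, the same argument applies to $\bar\cA$. So the eigenvalues of $\cA$ and $\bar\cA$ on $\Psi$ depend only on the line $\C\beta$.

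Let $Z$ act on $\cH_c$ by $e^{2\pi\sqrt{-1}\,c/N}$. Since $\bH_k(x)$ maps $\cH_c$ to $\cH_{c-k}$, the operator $Z$ permutes the joint eigenspaces of the Hecke operators, and it multiplies $\beta$ by a root of unity. The sum of the eigenspaces with a given line $\C\beta$ is therefore $Z$-stable. So it is the direct sum of its intersections with the $\cH_c$. By Theorem \ref{hecke}, $\cH_0=M^\sing_\chi$ has an orthonormal basis $\{\Psi_n\}$ of joint eigenvectors of $\cA$ and $\bar\cA$.

Let $a_n$ and $a_n'$ be the eigenvalues of $A$ and $A^*$ on $\Psi_n$. For smooth vectors $\Psi,\Psi'\in\cH_0$, the definition of an eigenvector gives
\[
\langle A\Psi,\Psi_n\rangle=\ov{a_n'}\,\langle\Psi,\Psi_n\rangle,\qquad
\langle A^*\Psi',\Psi_n\rangle=\ov{a_n}\,\langle\Psi',\Psi_n\rangle .
\]
Expand both sides of $\langle A\Psi,\Psi'\rangle=\langle\Psi,A^*\Psi'\rangle$ in the basis. Since smooth vectors are dense, we obtain $\ov{a_n'}=a_n$. The expansion of $A\Psi$ follows.

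Finally, suppose that a bounded set contains $\cD_{\Psi_n}$ for infinitely many $n$. Then $\cH$ contains an infinite orthonormal sequence of joint eigenvectors of the Hecke operators whose opers lie in this set. Let $\beta_1,\beta_2,\dots$ be their eigenvalues for $\bH_1(x)$. They tend to zero pointwise, because $\bH_1(x)$ is compact. They also satisfy $\|\tilde\beta_n(x)\|\le|1-x|^{1/2}I_1(x)$. By \eqref{mellin} and dominated convergence, the integrals in Lemma \ref{order}(ii) tend to zero. But the coefficients of the equations \eqref{euler}, normalized by $r_N=1$, are uniformly bounded on a fixed disc. This contradicts Lemma \ref{order}(ii).
\end{proof}

Following \cite{EFK2}, we say that a differential operator on $X=\C\setminus\{z_0,\dots,z_\ell\}$ has \emph{real monodromy} if its local system of solutions is isomorphic to its complex conjugate.

\begin{thm}\label{real}
For $F=\C$, each oper $\cD_{\Psi_n}$ has real monodromy.
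\end{thm}

\begin{proof}
By construction, $\cD_{\Psi_n}=\cD_\Psi$ for some joint eigenvector $\Psi$ of the Hecke operators. Let $\beta$ be as above. We have $\bar A=\iota(A)^*$ for $A\in\cA$. So \eqref{antipode} and Theorem \ref{main} show that the antiholomorphic equation of Proposition \ref{oper} is the complex conjugate of the formal adjoint equation. Thus
\[
\cD_\Psi\,\beta=0,\qquad \ov{\cD_\Psi^\dagger}\,\beta=0 .
\]
Let $\mathbb L$ be the local system of solutions of $\cD_\Psi$. The solutions of $\cD_\Psi^\dagger$ form the dual local system $\mathbb L^\vee$. Locally, therefore,
\[
\beta=\sum_{a,b}c_{ab}\,y_a\,\ov{y^\vee_b}
\]
for bases $\{y_a\}$ of $\mathbb L$ and $\{y_b^\vee\}$ of $\mathbb L^\vee$ and constants $c_{ab}$. Since $\beta$ is single-valued, $(c_{ab})$ defines a morphism of local systems $\ov{\mathbb L}\to\mathbb L$.

Let $n'$ be the rank of its image. The image is the solution system of a monic operator of order $n'$ with single-valued meromorphic coefficients, and this operator kills $\beta$. Its coefficients are meromorphic at $0$ as well, because $\cD_\Psi$ has a regular singularity there. By Lemma \ref{order}(i), $n'=N$. Hence the morphism is an isomorphism.
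\end{proof}

\begin{rem}
\begin{enumerate}
\item[(i)] Theorem \ref{main} extends the Gaudin Hamiltonians from the smooth vectors to strongly commuting normal operators with discrete joint spectrum. We have not shown that this extension is unique.
\item[(ii)] For $F=\C$ and $\pi_0=\dots=\pi_\ell$, the analytic Langlands correspondence further predicts that the spectrum on each $\cH_c$ is simple, and that every oper with real monodromy and the prescribed local exponents occurs. We prove neither statement here.
\item[(iii)] Propositions \ref{commute} and \ref{compact} use only the finiteness of the measure and the rigidity \eqref{rigid}. Other rigid configurations of flags may therefore give an approach to the compactness conjecture for other groups.
\end{enumerate}
\end{rem}

\end{document}
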